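\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Par}[Th]{}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\bE{\mathbf E}
\newcommand\bF{\mathbf F}
\newcommand\ff{\mathbf f}
\newcommand\ptens{\mathbin{\widehat\otimes}}

\begin{document}

\title{A holomorphic homeomorphism which is not biholomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a holomorphic homeomorphism between complex Banach spaces need not be biholomorphic. In fact, there is a separable complex Banach space with a polynomial self-homeomorphism of degree at most three whose inverse is nowhere Fr\'echet differentiable. The construction shrinks the fibres of a polynomial by alternately adjoining tensor-valued coordinates and passing to spaces of maps. It also shows that non-isomorphic Banach spaces can be polynomially homeomorphic. Finally, we note that the inverse of a holomorphic homeomorphism is holomorphic as soon as it is H\"older continuous of exponent greater than $1/3$.
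\end{abstract}

\maketitle

\section{Introduction}

It has been known since the work of Osgood and Clements, early in the last century, that a holomorphic bijection between open subsets of $\mathbb C^n$ has a holomorphic inverse. In particular, one can tell from the underlying continuous map whether a morphism of complex manifolds is an isomorphism.

The corresponding question for Banach spaces is an old problem of infinite-dimensional holomorphy. In the form most favourable to a positive answer, it asks whether a holomorphic \emph{homeomorphism} between open subsets of complex Banach spaces is biholomorphic. There are positive results under further hypotheses. Abts \cite{abts} proved that an injective holomorphic Fredholm map of index zero is biholomorphic onto an open set. Recently, Dimant, Garc\'ia-Lirola, Guerrero-Viu and Proch\'azka \cite[Lemma 3.13 and Proposition 3.14]{dggp} obtained the holomorphy of the inverse for bi-Lipschitz holomorphic bijections. To our knowledge, the case of a general homeomorphism has remained open.

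The usual finite-dimensional proofs rest on the zero sets of scalar functions, such as the Jacobian determinant. Our construction is reminiscent of the principle that in infinite dimensions, the role of scalar functions has to be taken by maps with values in arbitrary model spaces. It is due to Douady \cite{douady}, and Alldridge \cite{alldridge} made it the basis of a treatment of supermanifolds and their spaces of maps. We need none of the theorems in these papers. Given a polynomial on a space $E$, we adjoin new coordinates with values in tensor products of $E$ itself. A single such coordinate can vanish at a prescribed point and, wherever it does not vanish, determine the point of $E$ with an estimate in norm. We then replace source and target by spaces of maps on $[0,1]$, in which two points of a fibre can be joined by cutting and pasting, and repeat the process.

In the limit, this gives a polynomial homeomorphism between separable Banach spaces whose derivative is nowhere invertible (Theorem \ref{th:main}). So the answer to the question is negative. Some of the ingredients have a history. Obtaining a homeomorphism by successively shrinking fibres is a standard strategy in topology, going back to Bing; see Toru\'nczyk \cite{torunczyk} for infinite dimensions. Our auxiliary polynomials are modelled on the counterexamples to Sard's theorem in \cite{kupka,bonic}. To select approximate solutions continuously, we use a theorem of Bressan--Colombo \cite{bc}.

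We end with two applications and a complement. First, the degree can be lowered to three, and source and target can be taken equal (Corollary \ref{cor:cubic}). Secondly, a polynomial homeomorphism need not preserve the isomorphism class of a Banach space (Corollary \ref{cor:noniso}). Thirdly, in the positive direction, the Lipschitz condition on the inverse mentioned above can be weakened to a H\"older condition of any exponent greater than $1/3$ (Proposition \ref{prop:hoelder}). The spaces in our examples are built for the purpose and contain $c_0$; the construction says nothing about reflexive spaces.

\section{A construction of polynomial homeomorphisms}

\subsection{Spaces of maps}

\begin{Par}
In this section, all Banach spaces are complex and separable. Finite direct sums carry the sum norm, and $\ptens$ is the completed projective tensor product. Polynomials are understood to be continuous. We use two standard facts. If a sequence of polynomials of degree $\leqslant5$ converges pointwise and is uniformly bounded on bounded sets, then its limit is a polynomial of degree $\leqslant5$. By Cauchy's estimates, a bound for a polynomial on a ball gives a bound for its Lipschitz constant on the concentric ball of half the radius.

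We write $L^p(E^0)$ for the Bochner space $L^p([0,1];E^0)$, and $|S|$ for the measure of a set $S$. By H\"older's inequality, a polynomial $g:E^0\to F^0$ of degree $\leqslant5$ induces a polynomial
\[
g_*:L^5(E^0)\to L^1(F^0),\qquad g_*(x)=g\circ x.
\]
\end{Par}

\begin{Def}
We call $g$ \emph{coercive} if $\|x\|^5\leqslant C(1+\|g(x)\|)$ for some $C$ and all $x$. In this case, $g_*$ is coercive, too.

A \emph{gauge} on $L^5(E^0)$ is a pseudometric
\[
d(a,b)=\int_0^1d^0(a(\omega),b(\omega))\,d\omega,
\]
where $d^0$ is a pseudometric on $E^0$ such that $d^0(x,x')\leqslant\min(1,\|x-x'\|)$. Thus
\[
d(a,b)\leqslant\|a-b\|\quad\text{and}\quad d(a,b)\leqslant|\{a\neq b\}|.
\]
The largest gauge, denoted $d_{\max}$, metrises convergence in measure.

For $r>0$, an \emph{$r$-section} of $g_*$ is a map $\sigma:L^1(F^0)\to L^5(E^0)$, continuous from the norm to $d_{\max}$, such that $\|g_*(\sigma y)-y\|\leqslant r$ for all $y$.
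\end{Def}

A subset of $L^1(E^0)$ is \emph{decomposable} if with $a$ and $b$, it contains $1_Sa+(1-1_S)b$ for every measurable $S$. By \cite[Theorem 3]{bc}, every lower semicontinuous map from a separable metric space to the non-empty closed decomposable subsets of $L^1(E^0)$ has a continuous selection. We need the following consequence.

\begin{Lem}\label{lem:select}
Let $(O_i)_{i\geqslant1}$ be an open cover of a Banach space $F^0$. One may assign to each $Y\in L^1(F^0)$ a measurable function $I_Y:[0,1]\to\{1,2,\dots\}$ such that $Y(\omega)\in O_{I_Y(\omega)}$ a.e., and $|\{I_{Y'}\neq I_Y\}|\to0$ as $Y'\to Y$.
\end{Lem}

\begin{proof}
Identify $i$ with the unit vector $e_i\in\ell^1$. The functions $I$ with $Y(\omega)\in O_{I(\omega)}$ a.e.\ form a non-empty closed decomposable set $\mathcal I(Y)\subset L^1(\ell^1)$. Let $I\in\mathcal I(Y)$ and $Y_n\to Y$. Since the $O_i$ are open, the measure of the set where $Y_n(\omega)\notin O_{I(\omega)}$ tends to zero. Changing $I$ on this set, we obtain elements of $\mathcal I(Y_n)$ converging to $I$. So $\mathcal I$ is lower semicontinuous, and any continuous selection will do.
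\end{proof}

\subsection{Polynomials with prescribed values}

\begin{Par}\label{par:psi}
Let $V$ be a Banach space and $G=\mathbb C\oplus\ell^1\oplus\ell^1(\mathbb N^4)$. Let $Z$ be the $\ell^1$-sum of copies of $G\oplus V$, indexed by $0,1,2,\dots$; we call these copies \emph{slots}. Write $Z_{<i}$ for the sum of the slots $0,\dots,i-1$. For $z\in Z$, let $|z|$ be the sum of the norms of the components of $z$ in the slots $1,2,\dots$

Fix $0<\eps<1$ and vectors $c_i\in Z_{<i}$, $i\geqslant1$. Put $\tau_i=(\eps^5+\|c_i\|)^{1/5}\geqslant\eps$, and
\[
\psi_i(t)=\begin{cases}t^4(5\tau_i-4t)&\tau_i\leqslant1,\\ t^5&\tau_i>1,\end{cases}
\qquad\phi_i=\frac{\psi_i}{\tau_i^5},\qquad\theta_i(t)=\frac{t-\tau_i}{\max(1,\tau_i)}.
\]
Then $\phi_i(\tau_i)=1$, and $\phi_i'(\tau_i)=0$ if $\tau_i\leqslant1$.

For $h=(t_i)_{i\geqslant1}\in\ell^1$, let $h_{<i}$ and $h_{\leqslant i}$ denote the truncations. With $M=600$, define
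\[
\Gamma_i(h)=M\bigl(t_i^4\theta_i(t_i),\ t_ih_{<i},\ t_ih_{<i}\otimes h_{\leqslant i}^{\otimes3}\bigr)\in G,
\]
considered as an element of the slot $i$, and
\[
\Psi(h)=\sum_{i\geqslant1}\bigl(\phi_i(t_i)c_i+\Gamma_i(h)\bigr).
\]
\end{Par}

\begin{Lem}\label{lem:psi}
The map $\Psi:\ell^1\to Z$ is a polynomial of degree $\leqslant5$ with $\Psi(\tau_ie_i)=c_i$. For all $h$, we have
\begin{gather}
\|\Psi(h)\|\leqslant4M(\|h\|^2+\|h\|^5),\qquad\|h\|^5\leqslant5(\eps^5+\|\Psi(h)\|),\label{eq:psi}\\
\sum\nolimits_i|\phi_i(t_i)|\,(\eps^5+|c_i|)\leqslant\eps^5+|\Psi(h)|.\label{eq:sharp}
\end{gather}
\end{Lem}

\begin{proof}
We omit the arguments $t_i$ and $h$. With $s_i=\|h_{<i}\|$, we have
\[
\|\Gamma_i\|=M|t_i|^4|\theta_i|+M|t_i|s_i\bigl(1+(s_i+|t_i|)^3\bigr),\qquad|\psi_i|\leqslant9|t_i|^2(1+|t_i|^3),
\]
and $|\theta_i|\leqslant1+|t_i|$. Hence
\begin{equation}\label{eq:upper}
\sum\nolimits_i(|\psi_i|+\|\Gamma_i\|)\leqslant4M\|h\|^2(1+\|h\|^3).
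\end{equation}
As $\|\phi_ic_i\|\leqslant|\psi_i|$, it follows that $\Psi$ is a polynomial satisfying the first estimate in \eqref{eq:psi}. Its value at $\tau_ie_i$ is clear.

Let $N$ be either $\|\cdot\|$ or $|\cdot|$. We claim that
\begin{equation}\label{eq:master}
\sum\nolimits_i|\phi_i|\,(\eps^5+N(c_i))+\tfrac12\sum\nolimits_i\|\Gamma_i\|\leqslant\eps^5+N(\Psi(h)).
\end{equation}
We may assume $h\neq0$. Then there is a last index $n$ such that $|t_n|>16s_n$. The vectors $c_n,\Gamma_n,\Gamma_{n+1},\dots$ occupy disjoint sets of slots, so
\[
N(\Psi(h))\geqslant|\phi_n|N(c_n)+\sum_{i\geqslant n}\|\Gamma_i\|-\sum_{i\neq n}|\psi_i|-\sum_{i<n}\|\Gamma_i\|.
\]
Since $|\phi_i|(\eps^5+N(c_i))\leqslant|\psi_i|$, the right hand side of \eqref{eq:master} minus the left is at least
\[
\Bigl[\tfrac12\|\Gamma_n\|-\eps^5(|\phi_n|-1)-2\sum_{i<n}(|\psi_i|+\|\Gamma_i\|)\Bigr]+\sum_{i>n}\bigl(\tfrac12\|\Gamma_i\|-2|\psi_i|\bigr).
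\]
For $i>n$, we have $|t_i|\leqslant16s_i$, so $|\psi_i|\leqslant144\|\Gamma_i\|/M$, and the last sum is non-negative.

With $s=t_n/\tau_n$, the number $\phi_n$ is $s^4(5-4s)$ or $s^5$. In both cases, $|\phi_n|-1\leqslant8|s|^4|s-1|$, whence $\eps^5(|\phi_n|-1)\leqslant8|t_n|^4|\theta_n|$. Moreover, \eqref{eq:upper} for $h_{<n}$ gives
\[
2\sum_{i<n}(|\psi_i|+\|\Gamma_i\|)\leqslant8Ms_n^2(1+s_n^3)\leqslant\tfrac12M|t_n|s_n(1+s_n^3).
\]
So the bracket is also non-negative. This proves \eqref{eq:master}, and in particular \eqref{eq:sharp}.

Finally, $|t_i|^5\leqslant|\psi_i|+5|t_i|^4|\theta_i|$, and therefore
\[
|t_i|(s_i+|t_i|)^4\leqslant|t_i|^5+4|t_i|s_i(s_i+|t_i|)^3\leqslant|\psi_i|+\tfrac12\|\Gamma_i\|.
\]
Since $\|h\|^5=\sum_i((s_i+|t_i|)^5-s_i^5)\leqslant5\sum_i|t_i|(s_i+|t_i|)^4$, the second estimate in \eqref{eq:psi} follows from \eqref{eq:master} with $N=\|\cdot\|$.
\end{proof}

\subsection{Tensor-valued coordinates}

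We now choose $V$ so that a slot can record a pair of points of a given space $E$, and define a map which reads this record off the last slots of significant size.

\begin{Par}\label{par:read}
Let $E=L^5(E^0)$, $U=E\oplus\ell^1$, and $V=U\oplus(U\ptens(E\oplus E))$. For $u\in U$ and $\xi\in E\oplus E$, write
\[
[u;\xi]=(u,u\otimes\xi)\in V.
\]
Let $Z$ be formed with this $V$. We denote by $v_n(z)$ the $V$-component of $z$ in the slot $n$.

Fix $R_1,R_2\geqslant1$ and $0<\mu<1$. Let $K\subset E$ be the convex set of all $a$ with $\|a(\omega)\|\leqslant R_1$ a.e. Let $a\mapsto\bar a$ be the pointwise radial retraction $E\to K$; it is $2$-Lipschitz. For $v=(u,v^1)\in V$, put
\[
D(v)=\inf\{\|v^1-u\otimes\xi\|:\|\xi\|\leqslant R_2\},
\]
and choose $\xi(v)=(\xi_1(v),\xi_2(v))$ of norm $\leqslant R_2$ with $\|v^1-u\otimes\xi(v)\|\leqslant D(v)+\mu^9$. No regularity is required of this choice. With $\chi(s)=\min(1,\max(0,s))$, define
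\begin{gather*}
p(v)=\chi(\mu^{-8}\|u\|-1)\,\chi(1-\mu^{-9}D(v)),\qquad q(v)=\chi(\mu^{-8}\|u\|-2),\\
\alpha(v)=(1-q(v))\,\overline{\xi_1(v)}+q(v)\,\overline{\xi_2(v)}\in K.
\end{gather*}
For $z\in Z$, set $A_{-1}(z)=0$ and
\[
A_n(z)=(1-p(v_n(z)))A_{n-1}(z)+p(v_n(z))\,\alpha(v_n(z)).
\]
This sequence is eventually constant. We denote its limit by $A(z)\in K$.
\end{Par}

\begin{Lem}\label{lem:read}
There is a constant $C$, depending only on $R_1$ and $R_2$, such that
\begin{equation}\label{eq:read}
\|A(z)-A(z')\|\leqslant C\mu+C\mu^{-9}\sum\nolimits_n\|v_n(z)-v_n(z')\|.
\end{equation}
Moreover, let $v=[u;\xi]$ with $\|\xi\|\leqslant R_2$. If $p(v)>0$, then $\|\xi(v)-\xi\|\leqslant\mu$. If $q(v)>0$, then $p(v)=1$. If $\|u\|\geqslant3\mu^8$, then $q(v)=1$.
\end{Lem}

\begin{proof}
The statements on $[u;\xi]$ hold because $D([u;\xi])=0$.

The function $D$ is $R_2$-Lipschitz, so $p$ and $q$ are $2R_2\mu^{-9}$-Lipschitz. If $p(v)$ and $p(v')$ are both positive, then
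\[
\mu^8\|\xi(v)-\xi(v')\|\leqslant\|u\otimes(\xi(v)-\xi(v'))\|\leqslant4\mu^9+R_2\|v-v'\|,
\]
and hence $\|\alpha(v)-\alpha(v')\|\leqslant8\mu+C'\mu^{-8}\|v-v'\|$.

Let $v=v_n(z)$, $v'=v_n(z')$, and $p_0=\min(p(v),p(v'))$. Replacing the larger of the two weights by $p_0$ causes an error of at most $2R_1|p(v)-p(v')|$. Thus
\[
\|A_n(z)-A_n(z')\|\leqslant(1-p_0)\|A_{n-1}(z)-A_{n-1}(z')\|+8p_0\mu+C''\mu^{-9}\|v-v'\|,
\]
and \eqref{eq:read} follows by induction.
\end{proof}

\subsection{Shrinking the fibres}

The following proposition is the inductive step. It extends $f$, up to a small error, to a polynomial with dense range whose value nearly determines the old variable $x$.

\begin{Prop}\label{prop:shrink}
Let $g$ be a coercive polynomial of degree $\leqslant5$, and $f=g_*:E\to F$. Let $0<\eps\leqslant\frac1{10}$, and let $\sigma$ be an $\eps^{10}$-section of $f$. Then there are a Banach space $Z$, a coercive polynomial of degree $\leqslant5$,
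\[
\Phi:E\oplus\ell^1\to F\oplus Z,\qquad\Phi(x,h)=\bigl(f(x)+B(h),\ \Psi(h)+W(x,h)\bigr),
\]
a map $\pi:F\oplus Z\to E$, and a constant $L\geqslant1$, such that the following holds for every gauge $d$ on $E$.
\begin{enumerate}[\normalfont(i)]
\item The polynomial $\Psi$ satisfies \eqref{eq:psi}, and the polynomials $B$ and $W$ satisfy
\[
\|B(h)\|\leqslant\eps(1+\|h\|^5),\qquad\|W(x,h)\|\leqslant\eps(1+\|x\|+\|h\|)^4.
\]
\item For all $w=(y,z)$ and $w'=(y',z')$, we have
\[
d(\pi w,\pi w')\leqslant\eps+L\|w-w'\|+d(\sigma y,\sigma y').
\]
\item There is a dense sequence $w_i=\Phi(a_i,\tau_ie_i)$ in $F\oplus Z$ with $d(a_i,\pi w_i)\leqslant\eps$.
\item Let $\|x\|\leqslant1/\eps$, $\|h\|\leqslant\frac12$, and $w=(y,z)=\Phi(x,h)$. Then there is $y^*\in F$ such that $\|y^*-y\|\leqslant\eps$ and
\[
d(x,\pi w)\leqslant3\eps+d(\sigma y,\sigma y^*).
\]
\end{enumerate}
\end{Prop}

The proof requires a device for turning an element of $K$ into an approximate solution of $f(x)=y$.

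\begin{Par}
Keep the assumptions of the proposition. We use the notation of \ref{par:read}, with
\[
R=1/\eps,\qquad R_1=2(R+1)/\eps,\qquad R_2=2R+R_1/\eps.
\]
By Markov's inequality,
\begin{equation}\label{eq:trunc}
|\{\bar a\neq a\}|\leqslant\eps/2\quad\text{whenever }\|a\|\leqslant R+1.
\end{equation}
For $a\in K$, $w=(y,z)\in F\oplus Z$ and $0\leqslant s\leqslant1$, let
\[
T(z)=\frac\eps{40}(\eps^5+|z|),\qquad J(a,y,s)=\min_{|S|\leqslant\eps}\int_{[0,s]\setminus S}\|g(a(\omega))-y(\omega)\|\,d\omega.
\]
The minimum is attained on a set where the integrand is largest. As a function of $s$, $J$ is continuous and non-decreasing, and it vanishes at $0$. Define
\[
\nu(a,w)=\max\{s\in[0,1]:J(a,y,s)\leqslant(1-\eps s/8)T(z)\}.
\]
The right hand side of this inequality is strictly decreasing in $s$, and equality holds at $s=\nu(a,w)$ if $\nu(a,w)<1$. Let $\Pi(a,w)\in E$ be the function equal to $a$ on $[0,\nu(a,w)]$ and to $\sigma y$ elsewhere.
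\end{Par}

\begin{Lem}\label{lem:cut}
Let $d$ be a gauge on $E$ and $w=(y,z)$.
\begin{enumerate}[\normalfont(1)]
\item There is a constant $C$, depending only on $g$ and $\eps$, such that for $a,a'\in K$ and $w'=(y',z')$,
\[
d(\Pi(a,w),\Pi(a',w'))\leqslant C(\|a-a'\|+\|w-w'\|)+d(\sigma y,\sigma y').
\]
\item If $\|x\|\leqslant R$ and $\|f(x)-y\|\leqslant(1+\eps/8)^2T(z)$, then $d(\Pi(\bar x,w),x)\leqslant\eps$.
\item Let $\tilde a\in K$, $\nu=\nu(\tilde a,w)$, and $a'=\Pi(\tilde a,w)$. Let $S\subset[0,\nu]$ realise the minimum $J(\tilde a,y,\nu)$, and let $a$ equal $\sigma y$ on $S$ and $a'$ elsewhere. Then
\[
\|f(a)-y\|\leqslant(1+\eps/8)T(z).
\]
If $\|a\|\leqslant R+1$, then $\|a'-a\|\leqslant2R_1$, and $d(\Pi(b,w),a)\leqslant2\eps$ for every $b$ on either of the line segments $[\tilde a,\overline{a'}]$ and $[\overline{a'},\bar a]$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1). Let $\nu=\nu(a,w)$ and $\nu'=\nu(a',w')$. If, say, $\nu<\nu'$, then
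\[
J(a,y,\nu)=(1-\eps\nu/8)T(z),\qquad J(a',y',\nu)\leqslant(1-\eps\nu'/8)T(z').
\]
Subtracting, we find
\[
\tfrac18\eps(\nu'-\nu)T(z)\leqslant\|f(a)-f(a')\|+\|y-y'\|+|T(z)-T(z')|.
\]
Now $T\geqslant\eps^6/40$, and $f$ is Lipschitz on $K$. The claim follows, since the left hand side in (1) is at most $\|a-a'\|+|\nu-\nu'|+d(\sigma y,\sigma y')$.

(2). Some set of measure $\eps/2$ carries at least the fraction $\eps/2$ of the integral defining $\|f(x)-y\|$. Removing this set and $\{\bar x\neq x\}$, we get
\[
J(\bar x,y,1)\leqslant(1-\eps/2)(1+\eps/8)^2T(z)\leqslant(1-\eps/8)T(z).
\]
So $\Pi(\bar x,w)=\bar x$, and \eqref{eq:trunc} applies.

(3). We have $a=\tilde a$ on $[0,\nu]\setminus S$, and $a=\sigma y$ elsewhere. Therefore $\|f(a)-y\|\leqslant T(z)+\eps^{10}\leqslant(1+\eps/8)T(z)$. Let $\|a\|\leqslant R+1$. Then $a'-a=1_S(\tilde a-a)$ has norm at most $R_1+R+1\leqslant2R_1$.

If $b$ is on the first segment, then $b=\tilde a$ on $[0,\nu]$. Hence $\nu(b,w)=\nu$ and $\Pi(b,w)=a'$, which equals $a$ off $S$. If $b$ is on the second segment, then $b=\bar a$ off $S$. In particular, $b=\tilde a$ on $[0,\nu]\setminus S$, so $J(b,y,\nu)\leqslant J(\tilde a,y,\nu)$ and $\nu(b,w)\geqslant\nu$. As $a=\sigma y$ on $(\nu,1]$, it follows that $\Pi(b,w)=a$ off $S\cup\{\bar a\neq a\}$.
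\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shrink}]
The parameter $\mu$ will be taken sufficiently small. All constants implied by the symbol $O$ depend only on $g$ and $\eps$. Define
\[
\pi(w)=\Pi(A(z),w)\quad\text{for }w=(y,z).
\]
For small $\mu$ and a suitable $L$ depending on $\mu$, assertion (ii) follows from \eqref{eq:read} and Lemma \ref{lem:cut}(1).

Choose a dense sequence $w_i=(y_i,z_i)$, $i\geqslant1$, with $z_i\in Z_{<i}$. Let $a_i'$ and $a_i$ be the functions which Lemma \ref{lem:cut}(3) associates with $\tilde a_i=A(z_i)$ and $w_i$. Fix a unit vector $u_0\in U$, and put
\[
W_0(x)=[\mu^4u_0;(x,x)],\qquad c_i=z_i-W_0(a_i),\qquad b_i=y_i-f(a_i),
\]
where $W_0(x)$ is placed in the slot $0$. Let $\Psi$, $\tau_i$, $\phi_i$, $\psi_i$ be given by \ref{par:psi} for these $c_i$, and set
\[
B(h)=\sum\nolimits_i\phi_i(t_i)b_i.
\]
Since $|c_i|=|z_i|$, we have
\begin{equation}\label{eq:b}
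\|b_i\|\leqslant(1+\eps/8)\tfrac\eps{40}(\eps^5+|c_i|)\leqslant\tfrac\eps{20}\tau_i^5.
\end{equation}
So $\|B(h)\|\leqslant\frac\eps{20}\sum_i|\psi_i(t_i)|\leqslant\eps(1+\|h\|^5)$.

Let $k_i=(a_i'-a_i)/\tau_i$ if $\|a_i\|\leqslant R+1$, and $k_i=0$ otherwise. Then $\|k_i\|\leqslant2R_1/\eps$. For $i\geqslant1$, define
\[
u_i(x,h)=\frac{(x-a_i,\ h-\tau_ie_i)}{1+\|a_i\|+\tau_i},\qquad
W_i(x,h)=\bigl[\eta t_i^2u_i(x,h);(x+t_ik_i,x)\bigr],
\]
where $W_i$ is placed in the slot $i$. Let $W=\sum_{i\geqslant0}W_i$. As $\|u_i\|\leqslant1+\|x\|+\|h\|$, we may fix $\eta>0$, depending only on $\eps$, such that for all small $\mu$,
\begin{equation}\label{eq:w}
\|W(x,h)\|\leqslant\frac{\eps^6}{8(R+2)^4}(1+\|x\|+\|h\|)^4.
\end{equation}
This defines $\Phi$ and proves (i). The coercivity of $\Phi$ follows from that of $f$ and from (i), because $\eps<\frac15$.

All $W_j$ with $j\geqslant1$ vanish at $(a_i,\tau_ie_i)$, so $\Phi(a_i,\tau_ie_i)=w_i$. Moreover, $a_i$ and $\pi w_i=a_i'$ agree off a set of measure $\leqslant\eps$. This is (iii).

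It remains to prove (iv). Let $x,h,w=(y,z)$ be as stated there. The pairs $(x,x)$ and $(x+t_ik_i,x)$ have norm $\leqslant R_2$, so the second part of Lemma \ref{lem:read} applies to every $W_i$. Put $\Delta_i=\|x-a_i\|+\|h-\tau_ie_i\|$, and distinguish two cases.

Assume first that $\Delta_j<\mu^6$ for some $j$. Then $\|a_j\|\leqslant R+1$ and $\tau_j\leqslant1$. By (i) and Cauchy's estimates, $w=w_j+O(\mu^6)$. Because $\phi_j'(\tau_j)=0$, we have $\phi_j(t_j)c_j=c_j+O(\mu^{12})$. The terms $\phi_i(t_i)c_i$ and $W_i$ with $i\neq0,j$ have total norm $O(\sum_{i\neq j}|t_i|^2)=O(\mu^{12})$, and $W_0(x)=W_0(a_j)+O(\mu^{10})$. The $\Gamma_i$ have no $V$-component. Thus, the $V$-components of $z$ and of $z_j+W_j$ differ by $O(\mu^{10})$ in total, and \eqref{eq:read} gives
\[
A(z)=A(z_j+W_j)+O(\mu)=(1-p(W_j))\,\tilde a_j+p(W_j)\,\alpha(W_j)+O(\mu).
\]
The pair recorded by $W_j$ is $(x+t_jk_j,x)=(a_j',a_j)+O(\mu^6)$, and we have $q(W_j)=0$ or $p(W_j)=1$. Therefore, $A(z)=b+O(\mu)$ for some $b$ on one of the segments $[\tilde a_j,\overline{a_j'}]$ and $[\overline{a_j'},\overline{a_j}]$. By Lemma \ref{lem:cut}(1) and (3),
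\[
d(x,\pi w)\leqslant2\eps+O(\mu)+d(\sigma y,\sigma y_j),
\]
and we take $y^*=y_j$.

Now assume that $\Delta_i\geqslant\mu^6$ for all $i$. Let $m_0=\mu^4$ and $m_i=\eta|t_i|^2\|u_i\|$ for $i\geqslant1$. Let $n\geqslant0$ be the last index with $m_n\geqslant3\mu^8$. Observe that
\[
\|u_i\|\geqslant\Delta_i/(R+2+\Delta_i).
\]
Let $i>n$. If $|t_i|\geqslant\eps/2$, then $m_i$ is at least a fixed multiple of $\mu^6$, which is impossible for small $\mu$. So $|t_i|<\eps/2$. Then $\Delta_i\geqslant\eps/2$, and $m_i<3\mu^8$ gives $t_i=O(\mu^4)$.

Set $z^*=z-\sum_{i>n}\phi_i(t_i)c_i$. Then $\|z-z^*\|\leqslant9\sum_{i>n}|t_i|^4=O(\mu^{12})$. Since $c_i\in Z_{<i}$, we have $v_i(z^*)=W_i$ for all $i\geqslant n$. Now $p(W_n)=q(W_n)=1$, so $A_n(z^*)=\bar x+O(\mu)$. For $i>n$, the pair recorded by $W_i$ is $(x,x)+O(\mu^4)$, so $\alpha(W_i)=\bar x+O(\mu)$ whenever $p(W_i)>0$. As $A(z^*)$ is a convex combination of these points, \eqref{eq:read} yields
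\[
A(z)=A(z^*)+O(\mu)=\bar x+O(\mu).
\]
On the other hand, by \eqref{eq:b}, \eqref{eq:sharp} and \eqref{eq:w},
\[
\|f(x)-y\|=\|B(h)\|\leqslant(1+\eps/8)\tfrac\eps{40}(\eps^5+|\Psi(h)|)\leqslant(1+\eps/8)^2T(z).
\]
By Lemma \ref{lem:cut}(1) and (2), $d(x,\pi w)\leqslant\eps+O(\mu)$, and we take $y^*=y$. In both cases, (iv) holds once $\mu$ is small enough.
\end{proof}

In order to iterate, we need sections of $\Phi_*$. For a gauge $d$ on $E$, let $d'$ be the gauge on $L^5(E\oplus\ell^1)$ obtained by integrating the pseudometric $((x,h),(x',h'))\mapsto d(x,x')$.

\begin{Cor}\label{cor:section}
In the situation of Proposition \ref{prop:shrink}, $\Phi_*$ has for every $r>0$ an $r$-section $\sigma'$ such that
\[
d'(\sigma'Y,\sigma'Y')\leqslant7\eps+L\|Y-Y'\|+\int_0^1d\bigl(\sigma(y(\omega)),\sigma(y'(\omega))\bigr)\,d\omega
\]
for all gauges $d$ on $E$ and all $Y=(y,z)$, $Y'=(y',z')$ in $L^1(F\oplus Z)$.
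\end{Cor}

\begin{proof}
Let $O_i$ be the set of all $w=(y,z)$ such that $\|w-w_i\|<\min(r,\eps/L)$ and $d_{\max}(\sigma y,\sigma y_i)<\eps$. Since $\sigma$ is continuous and $(w_i)$ is dense, these sets form an open cover of $F\oplus Z$. With $I_Y$ as in Lemma \ref{lem:select}, let
\[
(\sigma'Y)(\omega)=(a_i,\tau_ie_i)\quad\text{where }i=I_Y(\omega).
\]
This function is in $L^5$ because $\Phi$ is coercive, so $\sigma'$ is an $r$-section. For $w\in O_i$ and $w'\in O_j$, (ii) and (iii) give
\[
d(a_i,a_j)\leqslant7\eps+L\|w-w'\|+d(\sigma y,\sigma y'),
\]
and it remains to integrate.
\end{proof}

\subsection{Passage to the limit}

\begin{Th}\label{th:main}
There are separable complex Banach spaces $\bE$, $\bF$ and a polynomial $\ff:\bE\to\bF$ of degree $\leqslant5$ which is a homeomorphism onto $\bF$, such that $d\ff(x)$ is not bounded below for any $x\in\bE$. In particular, $\ff^{-1}$ is nowhere Fr\'echet differentiable.
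\end{Th}

We first define $\ff$. Three lemmas will then show that it is a closed topological embedding.

\begin{Par}
Start with $E_0=F_0=0$, $f_0=0$, $\sigma_0=0$, and $\eps_1=10^{-3}$. Let $m\geqslant1$, and assume given $f_{m-1}:E_{m-1}\to F_{m-1}$, $\eps_m$, and an $\eps_m^{10}$-section $\sigma_{m-1}$. Proposition \ref{prop:shrink} provides a space $Z_m$, a polynomial
\[
\Phi_m:E_{m-1}\oplus\ell^1\to F_{m-1}\oplus Z_m,
\]
and $B_m$, $\Psi_m$, $W_m$, $\pi_m$, $L_m$. Put
\begin{gather}
E_m=L^5(E_{m-1}\oplus\ell^1),\qquad F_m=L^1(F_{m-1}\oplus Z_m),\qquad f_m=(\Phi_m)_*,\notag\\
\eps_{m+1}=\frac{2^{-m}\eps_m}{(m+1)^4(L_1+\dots+L_m)}.\label{eq:eps}
\end{gather}
Let $\sigma_m$ be an $\eps_{m+1}^{10}$-section of $f_m$ as in Corollary \ref{cor:section}. We denote by $\omega_m$ the variable in $[0,1]$ introduced at this step.

Let $\Omega_m$ be the space of sequences $(\omega_m,\omega_{m+1},\dots)$, with the product probability measure. Define the $c_0$-sums
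\[
\bE=\Bigl(\bigoplus_{m\geqslant1}L^5(\Omega_m;\ell^1)\Bigr)_{c_0},\qquad
\bF=\Bigl(\bigoplus_{m\geqslant1}L^1(\Omega_m;Z_m)\Bigr)_{c_0}.
\]
Let $x=(h_n)\in\bE$ and $y=(z_n)\in\bF$. By Fubini's theorem, their truncations may be regarded as elements
\begin{align*}
x_{\leqslant m}&\in L^5(\Omega_m;E_{m-1}\oplus\ell^1)=L^5(\Omega_{m+1};E_m),\\
y_{\leqslant m}&\in L^1(\Omega_m;F_{m-1}\oplus Z_m)=L^1(\Omega_{m+1};F_m).
\end{align*}
Their norms in these spaces satisfy $\|x_{\leqslant m}\|_5\leqslant m\|x\|$ and $\|y_{\leqslant m}\|_1=\sum_{n\leqslant m}\|z_n\|$. In this way, we consider
\[
P_m(x)=(B_m\circ h_m,\ W_m\circ x_{\leqslant m})
\]
as an element of $\bF$, supported in the first $m$ summands. By Proposition \ref{prop:shrink}(i),
\begin{equation}\label{eq:p}
\|P_m(x)\|\leqslant\|P_m(x)\|_1\leqslant17m^4\eps_m(1+\|x\|^5).
\end{equation}
In view of this and of \eqref{eq:psi}, the formula
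\[
\ff(x)=(\Psi_m\circ h_m)_{m\geqslant1}+\sum_{m\geqslant1}P_m(x)
\]
defines a polynomial $\bE\to\bF$ of degree $\leqslant5$. By induction on $m$, we have
\begin{equation}\label{eq:partial}
\Phi_m\circ x_{\leqslant m}=(\Psi_n\circ h_n)_{n\leqslant m}+\sum_{n\leqslant m}P_n(x).
\end{equation}

Let $\gamma_m=18\sum_{n\geqslant m}n^4\eps_n$. By \eqref{eq:eps}, $\gamma_m\leqslant36m^4\eps_m$. If $\ff(x)=(z_m)$, then \eqref{eq:psi} gives, almost everywhere on $\Omega_m$,
\begin{equation}\label{eq:pointwise}
\|h_m(\omega)\|^5\leqslant5\Bigl(\eps_m+\|z_m(\omega)\|+\sum_{n\geqslant m}\|P_n(x)_m(\omega)\|\Bigr).
\end{equation}
Integrating, and noting that $5\gamma_1\leqslant\frac12$, we obtain
\begin{equation}\label{eq:coercive}
\|h_m\|^5\leqslant5\|z_m\|+5\gamma_m(1+\|x\|^5),\qquad\|x\|^5\leqslant10\|\ff(x)\|+1.
\end{equation}
\end{Par}

\begin{Par}
Fix $k\geqslant1$. An element of $E_m$ is a tuple $(h_1,\dots,h_m)$, where $h_n$ is a function of $\omega_n,\dots,\omega_m$. For $m\geqslant k$, consider the gauge
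\[
d_m(x,x')=\int\min(1,\|h_k-h_k'\|)\,d\omega_k\cdots d\omega_m
\]
on $E_m$, so that $d_{m+1}=d_m'$. For $Y\in F_m$ and $s>0$, let
\[
o_m(Y,s)=\sup\{d_m(\sigma_mY,\sigma_mY'):\|Y'-Y\|<s\}\leqslant1.
\]
As $\sigma_m$ is continuous, $o_m(Y,s)$ is lower semicontinuous in $Y$ and tends to $0$ as $s\to0$.
\end{Par}

\begin{Lem}\label{lem:osc}
For every $y\in\bF$, we have $\int_{\Omega_{m+1}}o_m(y_{\leqslant m}(\omega),2\eps_{m+1})\,d\omega\to0$ as $m\to\infty$.
\end{Lem}

\begin{proof}
Let $k\leqslant l<m$, and $Y,Y'\in F_m$ with $\|Y-Y'\|<s$. Their truncations $Y_{\leqslant l}$ and $Y'_{\leqslant l}$ are $F_l$-valued functions of $\omega_{l+1},\dots,\omega_m$. They are at distance $<\sqrt s$ outside a set of measure $\leqslant\sqrt s$. Applying Corollary \ref{cor:section} a total of $m-l$ times, we conclude that
\[
o_m(Y,s)\leqslant7\sum_{n>l}\eps_n+s\sum_{n\leqslant m}L_n+\sqrt s+\int o_l(Y_{\leqslant l},\sqrt s)\,d\omega_{l+1}\cdots d\omega_m.
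\]
Take $Y=y_{\leqslant m}(\omega)$ and $s=2\eps_{m+1}$, and integrate over $\Omega_{m+1}$. As $m\to\infty$, the second and third terms tend to zero by \eqref{eq:eps}. The last becomes $\int_{\Omega_{l+1}}o_l(y_{\leqslant l},\sqrt s)$, which tends to zero by dominated convergence. Since $l$ was arbitrary, the claim follows.
\end{proof}

In the next two lemmas, $x^j=(h_m^j)$ is a sequence in $\bE$ such that $\ff(x^j)=(z_m^j)$ converges to some $y\in\bF$. Then $\sup_j\|z_m^j\|\to0$ as $m\to\infty$. So by \eqref{eq:coercive},
\begin{equation}\label{eq:tails}
C:=\sup\nolimits_j(1+\|x^j\|^5)<\infty\quad\text{and}\quad\lim_{m\to\infty}\sup\nolimits_j\|h_m^j\|=0.
\end{equation}

\begin{Lem}\label{lem:measure}
For every $k$, the sequence $(h_k^j)_j$ converges in measure.
\end{Lem}

\begin{proof}
Let $m\geqslant k$, and abbreviate $\eps=\eps_{m+1}$, $L=L_{m+1}$, and $w^j=\Phi_{m+1}\circ x^j_{\leqslant m+1}$. Let $Q^j$ be the set of all $\omega\in\Omega_{m+1}$ such that
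\[
\|x^j_{\leqslant m}(\omega)\|\leqslant1/\eps,\qquad\|h^j_{m+1}(\omega)\|\leqslant\tfrac12,\qquad\|w^j(\omega)-y_{\leqslant m+1}(\omega)\|<\eps/L.
\]
By \eqref{eq:p} and \eqref{eq:partial}, $\limsup_j\|w^j-y_{\leqslant m+1}\|_1\leqslant C\gamma_{m+2}$. Markov's inequality therefore gives
\[
\limsup_j|\Omega_{m+1}\setminus Q^j|\leqslant\kappa_m:=Cm\eps+2\sup\nolimits_j\|h^j_{m+1}\|+C\gamma_{m+2}L/\eps.
\]
By \eqref{eq:eps} and \eqref{eq:tails}, $\kappa_m\to0$.

For $\omega\in Q^j$, Proposition \ref{prop:shrink}(iv) and (ii) imply
\[
d_m\bigl(x^j_{\leqslant m}(\omega),\pi_{m+1}(y_{\leqslant m+1}(\omega))\bigr)\leqslant5\eps+3o_m(y_{\leqslant m}(\omega),2\eps).
\]
The second point on the left does not depend on $j$. So on $Q^i\cap Q^j$, the distance $d_m(x^i_{\leqslant m}(\omega),x^j_{\leqslant m}(\omega))$ is at most twice the right hand side. Integrating, we get
\[
\limsup_{i,j}\int_{\Omega_k}\min(1,\|h_k^i-h_k^j\|)\leqslant2\kappa_m+10\eps_{m+1}+6\int_{\Omega_{m+1}}o_m(y_{\leqslant m},2\eps_{m+1}).
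\]
Letting $m\to\infty$, we see from Lemma \ref{lem:osc} that $(h^j_k)_j$ is Cauchy in measure.
\end{proof}

\begin{Lem}\label{lem:norm}
The sequence $(x^j)$ converges in $\bE$.
\end{Lem}

\begin{proof}
Let $h_m$ be the limit in measure of $h_m^j$. By Fatou's lemma, $h_m\in L^5$, and the numbers $\beta_m=\limsup_j\|h_m^j-h_m\|^5$ are bounded. Let $S_m^j\subset\Omega_m$ be the set where $\|h_m^j(\omega)-h_m(\omega)\|>1$. Its measure tends to zero as $j\to\infty$, and on its complement, dominated convergence applies. Hence
\[
\beta_m=\limsup_j\int_{S_m^j}\|h_m^j(\omega)\|^5\,d\omega.
\]
In the same way, since $\|B_m(h)\|\leqslant\eps_m(1+\|h\|^5)$,
\begin{equation}\label{eq:defect}
\limsup_j\|B_m\circ h_m^j-B_m\circ h_m\|_1\leqslant\eps_m\beta_m.
\end{equation}

Now integrate \eqref{eq:pointwise} for $x^j$ over $S_m^j$. The sequence $z_m^j$ converges in $L^1$, and $P_m(x^j)_m=W_m\circ x^j_{\leqslant m}$ is bounded in $L^{5/4}$. So both are uniformly integrable, and contribute nothing in the limit. For $n>m$, $P_n(x^j)_m$ is a component of $B_n\circ h_n^j$. By \eqref{eq:defect}, it contributes at most $\eps_n\beta_n$. The series over $n$ converges in $L^1$ uniformly in $j$, by \eqref{eq:p}. Therefore
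\[
\beta_m\leqslant5\sum_{n>m}\eps_n\beta_n\leqslant\tfrac12\sup\nolimits_n\beta_n,
\]
and all $\beta_m$ vanish. Together with \eqref{eq:tails}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lem:norm}, a sequence in $\bE$ converges whenever its image under $\ff$ does. Applying this to a sequence which alternates between two points of a fibre, we see that $\ff$ is injective. It also follows that $\ff(\bE)$ is closed and that $\ff^{-1}$ is continuous on it.

We show that $\ff(\bE)$ is dense. Let $y=(z_n)\in\bF$ and $m\geqslant1$. The range of $\Phi_m$ is dense. Approximating by simple functions, we thus find $x=(h_1,\dots,h_m,0,0,\dots)$ with $\|\Phi_m\circ x_{\leqslant m}-y_{\leqslant m}\|_1\leqslant1/m$. By \eqref{eq:p}, \eqref{eq:partial} and \eqref{eq:coercive},
\[
\|\ff(x)-y\|\leqslant\frac1m+\sup_{n>m}\|z_n\|+\gamma_{m+1}\bigl(2+10\|y\|+10\|\ff(x)-y\|\bigr).
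\]
For large $m$, this makes $\|\ff(x)-y\|$ arbitrarily small. So $\ff$ is a homeomorphism onto $\bF$.

Finally, fix $x=(h_n)\in\bE$ and $0<s<\frac12$. Let $m$ be so large that $\|h_m\|\leqslant s$, and let $u$ lie in the $m$-th summand of $\bE$, with $\|u\|\leqslant s$. By \eqref{eq:psi} and \eqref{eq:p},
\[
\|\ff(x+u)-\ff(x)\|\leqslant64Ms^2+2\gamma_m\bigl(1+(1+\|x\|)^5\bigr).
\]
By Cauchy's estimate, the norm of $d\ff(x)$ on the $m$-th summand has upper limit at most $64Ms$ as $m\to\infty$. Since $s$ is arbitrary, $d\ff(x)$ is not bounded below. A Fr\'echet derivative of $\ff^{-1}$ at $\ff(x)$ would be a bounded left inverse of $d\ff(x)$, so there is none.
\end{proof}

\section{Applications}

\subsection{Cubic homeomorphisms}

The reduction of degree familiar from the Jacobian problem, due to Yagzhev and to Bass--Connell--Wright \cite{bcw}, carries over to Banach spaces if the auxiliary variables are tensor-valued.

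\begin{Cor}\label{cor:cubic}
There are a separable complex Banach space $X$ and a polynomial homeomorphism of $X$ onto itself, of degree $\leqslant3$, whose inverse is nowhere Fr\'echet differentiable.
\end{Cor}

\begin{proof}
Let $f:E\to F$ be a polynomial homeomorphism of degree $n\geqslant4$ whose derivative is nowhere bounded below. Write its leading term as $b(x^{\otimes2},x^{\otimes(n-2)})$, where $b$ is a bounded bilinear map on the projective tensor powers of $E$ of orders $2$ and $n-2$. The map
\[
(x,u,v)\mapsto\bigl(f(x)-b(u+x^{\otimes2},v+x^{\otimes(n-2)}),\ u+x^{\otimes2},\ v+x^{\otimes(n-2)}\bigr)
\]
has degree $\leqslant n-1$. It arises from $f\times\mathrm{id}$ by composing on both sides with polynomial automorphisms. So it is again a homeomorphism whose derivative is nowhere bounded below.

Starting from Theorem \ref{th:main}, we obtain in at most two steps such a map $f:E\to F$ of degree $\leqslant3$. For $X=c_0(E)\oplus c_0(F)$, we have $E\oplus X\cong X\cong F\oplus X$, and $f\times\mathrm{id}_X$ is as required.
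\end{proof}

\begin{Rem}
In the language of \cite{douady,alldridge}, the complex structure of $X$ is a structure functor, which assigns to each model space the sheaf of holomorphic maps into it. Pulling this functor back along the map of Corollary \ref{cor:cubic} gives a second complex manifold structure on the same topological space. Its structure functor is contained in the original one, and strictly so over every non-empty open set.
\end{Rem}

\subsection{Non-isomorphic model spaces}

Biholomorphic domains have isomorphic model spaces, as one sees by taking a derivative. For holomorphic homeomorphisms, even this weaker conclusion fails.

\begin{Cor}\label{cor:noniso}
There is a polynomial homeomorphism of $c_0(L^5(\ell^1))$ onto a Banach space which is not isomorphic to any of its subspaces.
\end{Cor}

\begin{proof}
The space $\bE$ is isometric to $c_0(L^5(\ell^1))$, and $\bF$ contains $L^1[0,1]$. Assume that $\bE$ has a subspace $Y$ isomorphic to $L^1[0,1]$. If none of the projections of $\bE$ onto finitely many summands were bounded below on $Y$, the usual gliding hump argument would produce a copy of $c_0$ in $Y$. This is impossible, as $L^1[0,1]$ is weakly sequentially complete. So $Y$ embeds into a finite sum of copies of $L^5(\ell^1)$.

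The Radon--Nikod\'ym property holds for $\ell^1$ and fails for $L^1[0,1]$. It passes to finite sums, to closed subspaces, and to Bochner spaces $L^p$ with $1<p<\infty$; see \cite{du}. This is a contradiction.
\end{proof}

\subsection{H\"older continuous inverses}

The inverse in any example of this kind has to be rough.

\begin{Prop}\label{prop:hoelder}
Let $f$ be a holomorphic homeomorphism between open subsets of complex Banach spaces $E$ and $F$. If $f^{-1}$ is H\"older continuous of exponent $\alpha>\frac13$ near $f(x)$, then it is holomorphic near $f(x)$.
\end{Prop}

\begin{proof}
Uniformly for unit vectors $e$, we have
\[
f(x+se)-f(x-se)=2s\,df(x)e+O(s^3)\quad\text{as }s\to0^+.
\]
By assumption, the left hand side has norm at least $cs^{1/\alpha}$, where $c>0$. Since $1/\alpha<3$, fixing a small $s$ shows that $df(x)$ is bounded below.

For $y\in F$ and small $t$, write $f(x)+ty=f(x+h_t)$, where $h_t\to0$. Then $ty=df(x)h_t+O(\|h_t\|^2)$, so $h_t=O(t)$ and $df(x)(h_t/t)\to y$. As the range of $df(x)$ is closed, it contains $y$. Thus $df(x)$ is invertible, and the inverse function theorem applies.
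\end{proof}

\begin{Rem}
Our construction gives no modulus of continuity for $\ff^{-1}$, because Lemma \ref{lem:select} provides none. We do not know whether the inverse in a counterexample can be uniformly continuous, nor whether the exponent $\frac13$ is optimal.
\end{Rem}

\end{document}
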